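\documentclass[11pt,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\p{\partial}
\def\o{\overline}
\def\mc{\mathcal}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Holomorphic discs and minimal log discrepancies]{Holomorphic discs and lower semicontinuity of minimal log discrepancies}
\author{Claude}
\date{Autonomous unpublished manuscript}

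\begin{abstract}
In this paper, we prove Ambro's conjecture that the minimal log discrepancy of a complex log pair is lower semicontinuous, in every dimension and with no restriction on the singularities. In particular, it never exceeds the dimension, as conjectured by Shokurov. The main tool is a maximum principle on a space of holomorphic discs, which produces discs of a definite size near any klt singularity.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

In this paper, we use holomorphic discs to study how the minimal log discrepancy $\mld(x;X,\Delta)$ of a log pair varies with the closed point $x$ (see Definition \ref{defmld}). All varieties are defined over $\CC$. This invariant equals $\dim X$ at a smooth point outside $\Delta$. Shokurov \cite{Sho1} conjectured that it is always at most $\dim X$, and Ambro \cite{Am} made the stronger conjecture that it is lower semicontinuous in $x$. By \cite{Sho2}, Ambro's conjecture and the ascending chain condition for minimal log discrepancies together imply the termination of log flips in the projective case.

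Ambro \cite{Am} proved his conjecture in dimension at most three and for toric pairs. Using arc spaces, Ein, Musta\c{t}\u{a} and Yasuda \cite{EMY} proved it for smooth $X$, and Ein and Musta\c{t}\u{a} \cite{EM} for normal local complete intersections. Nakamura \cite{Na} treated quotient singularities, and Nakamura and Shibata \cite{NS1} a class of klt hyperquotient singularities. For isolated Fano cone singularities, Li and Zhou \cite{LZ} obtained Shokurov's bound from orbifold rational curves. To our knowledge, in dimension four and higher even the existence of an upper bound depending only on the dimension was open.

Our approach has some resemblance to Wan's work on complex Finsler manifolds \cite{Wan}. He proves a Schwarz lemma by testing metrics on holomorphic discs and applying the maximum principle. He then reaches the canonical bundle by putting an $L^2$-metric on a space of holomorphic sections and taking a trace. We work on the space of discs itself. Our $L^2$-metric lives on sections of $f^*TX$, and we use a matrix factorization rather than the curvature formula of Berndtsson used in \cite{Wan}. The idea of varying an extremal disc along a frame that is unitary on the boundary comes from OpenAI's proof of Kobayashi's ampleness conjecture \cite{OAI}; see also \cite{Iw, LSWZ}. No result of these papers is used below. What is new here is that the target is singular and that the discs are kept away from its singular set.

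Let $\DD$ be the unit disc and $B\subset\CC^N$ the open unit ball.

\begin{thm}\label{thmA}
Let $X\subset\CC^N$ be an affine klt variety with $\ell K_X\sim0$ for some $\ell\geq1$. Let $S\subset X$ be a Zariski closed set of codimension at least two containing $\Sing X$ and $0$, and let $h\not\equiv0$ be a regular function on $X$ vanishing on $S$. For every $m\geq1$ there is $c>0$ with the following property. If $\gamma:(\CC,0)\to X$ is a holomorphic germ with $|\gamma(0)|<\frac12$ and $\ord_0\gamma^*I_S<m$, then there are $\epsilon>0$ and a holomorphic map $f:\DD\to X\cap B$ such that
\begin{align*}
f(z)\equiv\gamma(\epsilon z)\bmod z^m,\qquad f(\DD\setminus\{0\})\cap S=\emptyset,\qquad |h(f(\tfrac12))|\geq c.
\end{align*}
\end{thm}

The point is that $c$ does not depend on $\gamma$. As $\gamma(0)\to0$, the discs therefore subconverge to a disc through $0$ that is not contained in $\{h=0\}$. Near this limit we use the finite-dimensional model of Grinberg--Kazhdan and Drinfeld \cite{GK, Dr}. Log discrepancies appear there as codimensions, as they do in \cite{EMY}, and the theorem on the dimension of fibres gives our main result.

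\begin{thm}\label{thmB}
Let $(X,\Delta)$ be a log pair, and let $E$ be a prime divisor over $X$ with centre $W$. Then for every closed point $x\in W$,
\begin{align}\label{main}
\mld(x;X,\Delta)\leq a_E(X,\Delta)+\dim W.
\end{align}
\end{thm}

\begin{cor}\label{corC}
For every log pair $(X,\Delta)$, the function $x\mapsto\mld(x;X,\Delta)$ on closed points is lower semicontinuous in the Zariski topology, and $\mld(x;X,\Delta)\leq\dim X$.
\end{cor}

\begin{rem}
Of the two hypotheses in Shokurov's criterion for termination, only the ascending chain condition remains. We do not address it, nor the further conjecture that $\mld(x;X,\Delta)>\dim X-1$ forces $X$ to be smooth at $x$. Note also that Corollary \ref{corC} concerns a fixed pair. The analogous statement for families of varieties is false in general \cite{NS2}.
\end{rem}

\section{Minimal log discrepancies of log pairs}

This section collects the definitions and the results from birational geometry that we need, and translates the klt condition into an analytic inequality. Our general reference is \cite{KM}.

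A \emph{log pair} $(X,\Delta)$ consists of a normal variety $X$ and an effective $\RR$-divisor $\Delta$ such that $K_X+\Delta$ is $\RR$-Cartier. Let $\pi:Y\to X$ be proper and birational with $Y$ normal. A prime divisor $E\subset Y$ has \emph{centre} $\pi(E)$ and \emph{log discrepancy}
$$a_E(X,\Delta)=1+\ord_E\big(K_Y-\pi^*(K_X+\Delta)\big).$$
The pair is \emph{lc} if all these numbers are nonnegative. We call $X$ \emph{klt} if $(X,0)$ is a log pair whose log discrepancies are all positive.

\begin{defn}\label{defmld}
For an irreducible closed subset $W\subsetneq X$ with generic point $\eta_W$, set
$$\mld(\eta_W;X,\Delta)=\inf\{a_E(X,\Delta):\ E\text{ has centre }W\}.$$
If $W$ is a closed point $x$, we write $\mld(x;X,\Delta)$.
\end{defn}

Theorem \ref{thmB} and Corollary \ref{corC} are trivial for curves, so we assume $n=\dim X\geq2$. The points where $(X,\Delta)$ is not lc then form a closed set, on which $\mld(x;X,\Delta)=-\infty$.

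\begin{lemma}[{\cite[\S2]{Am}}]\label{generic}
Let $(X,\Delta)$ be lc and let $W\subsetneq X$ be irreducible and closed. For all closed points $x$ in a dense open subset of $W$,
$$\mld(x;X,\Delta)=\mld(\eta_W;X,\Delta)+\dim W.$$
\end{lemma}

\begin{lemma}[{Hacon; see \cite[Theorem 10.4]{Fu}}]\label{dlt}
Let $(X,\Delta)$ be a quasi-projective lc pair. There are a projective birational morphism $\nu:X'\to X$ and a $\QQ$-factorial dlt pair $(X',\Delta')$, with $\Delta'\geq 0$, such that $K_{X'}+\Delta'=\nu^*(K_X+\Delta)$. In particular, $X'$ is klt.
\end{lemma}

Let $X$ be normal and affine, and let $h\not\equiv0$ be a regular function vanishing on $\Sing X$. By an \emph{$h$-resolution} we mean the blow-up $\pi:Y\to X$ of an ideal $\mathfrak a$ with zero set in $\{h=0\}$, such that $Y$ is smooth and the reduced divisor $D=\{h\circ\pi=0\}$ has simple normal crossings. It exists by Hironaka's theorem. We may also require that a given divisor with centre in $\{h=0\}$ be a component of $D$ (see \cite[Lemma 2.45]{KM}), and that the fibre over a given point of $\{h=0\}$ be a union of components of $D$.

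For a section $\Omega$ of $\ell K_X$ and tangent vectors $\xi_i$ at a smooth point, $\Omega(\xi_1,\dots,\xi_n)$ denotes the value of $\Omega$ on $(\xi_1\wedge\dots\wedge\xi_n)^{\otimes\ell}$. The positivity of the log discrepancies of $X$ is used only in the next lemma.

\begin{lemma}\label{psi}
Let $X$ and $h$ be as in Theorem \ref{thmA}, and let $\Omega$ generate $\mc O_X(\ell K_X)$. There are a regular function $H\not\equiv0$ divisible by $h$, a continuous function $\psi:X\cap\o B\to[0,1]$ which is smooth where $H\neq0$, and constants $c,\beta>0$, such that
\begin{align}\label{psiineq}
\Big(\sum_{i=1}^n\p\bar\p\psi(\xi_i,\bar\xi_i)\Big)^n\geq c\,|h(w)|^{-\beta}\,|\Omega(\xi_1,\dots,\xi_n)|^{2/\ell}
\end{align}
whenever $w\in X\cap B$, $H(w)\neq0$ and $\xi_1,\dots,\xi_n\in T_wX$.
\end{lemma}

\begin{proof}
Take an $h$-resolution. A given point of $Y$ lies in a chart with coordinate ring $\CC[X][\mathfrak a/a]$, where $a\in\mathfrak a$ vanishes on this chart only along $D$. Choose local coordinates $y_1,\dots,y_n$ in this ring, centred at the point, with $D\subset\{y_1\cdots y_n=0\}$ nearby. Write $y_i=u_i/u_0$, with $u_i\in\CC[X]$ and $u_0$ a power of $a$. Near the point, each of $h,u_0,\dots,u_n$ is a monomial in $y$ times a unit.

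Cover the compact set $\pi^{-1}(X\cap\o B)$ by finitely many such small neighbourhoods, and write $t=|y_1\cdots y_n|\leq1$ on each. Since $X$ is klt, there are $k,A>0$ such that on all of them
$$|h|,|u_0|,\dots,|u_n|\geq ct^k,\qquad |\Omega(\p_{y_1},\dots,\p_{y_n})|^{2/\ell}\leq Ct^{2A-2}.$$
Let $\mc U$ be the finite set of all the functions $u_i$ that occur. Put $H=h\prod_{u\in\mc U}u$, $\delta=A/(2nk)$ and $\psi=c_0\sum_{u\in\mc U}|u|^{2\delta}$, with $c_0>0$ so small that $\psi\leq1$. We have $\p\bar\p|u|^{2\delta}=\delta^2|u|^{2\delta}|du/u|^2$ and $dy_i/y_i=du_i/u_i-du_0/u_0$. Hence, where $H\neq0$,
$$\p\bar\p\psi\geq ct^{2k\delta}\sum_i|dy_i/y_i|^2.$$
The determinant of $\p\bar\p\psi$ in the coordinates $y$ is thus at least $ct^{A-2}=ct^{-A}t^{2A-2}$. Since $t^{-A}\geq c|h|^{-A/k}$, the arithmetic-geometric mean inequality gives (\ref{psiineq}) with $\beta=A/k$.
\end{proof}

\section{Extremal discs in klt varieties}

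In this section we prove Theorem \ref{thmA}. Fix $X,S,h,m$ as in its statement and a generator $\Omega$ of $\mc O_X(\ell K_X)$. Unless we say otherwise, constants depend only on these data. Integrals and norms $\|\cdot\|_2$ on $\TT=\p\DD$ refer to the normalized measure $d\theta/2\pi$.

Let $g=(g_1,g_2,\dots)$ be a finite set of generators of the ideal of $S$ in $\CC[w_1,\dots,w_N]$, scaled so that $|g|\leq1$ on $\o B$. Put
$$\rho=(1-|w|^2)|g|^2,\qquad \varphi_0=(1-|w|^2)^{-1}.$$
We begin with a barrier for $S$. This is where its codimension matters.

\begin{lemma}\label{barrier}
There are a smooth function $\varphi_1>0$ on $B\setminus S$ and constants $C,k$ such that $|g|^{-2}\leq C\varphi_1^k$, and $\sum_{i=1}^n\p\bar\p\varphi_1(\xi_i,\bar\xi_i)\leq0$ for all orthonormal $\xi_1,\dots,\xi_n\in\CC^N$.
\end{lemma}

\begin{proof}
Let $\mu$ be the sum of the volume measures of the irreducible components of $S$, restricted to $3B$. An isolated point carries a unit mass. Set
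$$\varphi_1(w)=\int|w-\zeta|^{2-2n}d\mu(\zeta).$$
The trace of the Levi form of the integrand on the $\xi_i$ is
$$n(n-1)|w-\zeta|^{-2n-2}\Big(\sum_i|\langle\xi_i,w-\zeta\rangle|^2-|w-\zeta|^2\Big)\leq0.$$
Let $\zeta_0\in S$ be nearest to $w$. Since $0\in S$, we have $\delta=|w-\zeta_0|<1$. By Lelong's volume bound and $\dim S\leq n-2$, the ball of radius $\delta$ about $\zeta_0$ has $\mu$-measure at least $c\delta^{2n-4}$. So $\varphi_1\geq c\delta^{-2}$, and we conclude by the \L ojasiewicz inequality $|g|\geq c\delta^k$.
\end{proof}

For each $n$-element subset $I\subset\{1,\dots,N\}$ write $(dw_I)^{\otimes\ell}=J_I\Omega$. The functions $J_I$ are regular on $X$ by normality. The function
$$j=\log\sum_I|J_I|^{2/\ell}$$
is bounded above on $X\cap\o B$. On $X\setminus S$ it is smooth, being $-2/\ell$ times the logarithm of the Euclidean norm of $\Omega$. Let $\Pi(w)$ be the orthogonal projection onto $T_wX$. The functions $|dj|$ and $|d\Pi|$ are continuous and semialgebraic on $(X\setminus S)\cap\o B$. By \cite[Proposition 2.6.4]{BCR} there is an integer $p\geq1$ with
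\begin{align}\label{loj}
|dj|+|d\Pi|\leq C\rho^{-p}\quad\text{on }(X\setminus S)\cap B.
\end{align}

Let $\mc H$ be the space of holomorphic functions on $\DD$ whose derivative lies in the Hardy space $H^2$. It is a Hilbert space, compactly embedded in $C(\o\DD)$. It is also a Banach algebra in which the polynomials are dense, and its maximal ideal space is $\o\DD$. For $f\in\mc H^N$ with $f(\TT)\subset B\setminus S$, define
$$\mc E(f)=\int_\TT(1+|f'|^2)\,\rho(f)^{-2p}\ \geq1.$$

\begin{defn}
A \emph{good disc} is a map $f\in\mc H^N$ such that $f(\o\DD)\subset X\cap B$, $f(\o\DD\setminus\{0\})\cap S=\emptyset$ and $\ord_0(g\circ f)<m$. A \emph{field along $f$} is an element $s\in\mc H^N$ with $s(z)\in T_{f(z)}X$ for all $z\neq0$.
\end{defn}

Choose finitely many polynomial vector fields $V_a$ on $\CC^N$ which are tangent to $X$ and span $T_wX$ at every smooth point. Let $\Phi(w,t)$ be the composition of their flows at the times $t=(t_a)$. It is holomorphic near $\o B\times\{0\}$ and preserves $X$.

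\begin{lemma}\label{integrate}
There is an integer $m'$ with the following property. If $s$ is a field along a good disc $f$, then there is a holomorphic family $t\mapsto f_t\in\mc H^N$ of good discs, $t\in(\CC,0)$, with $f_0=f$, $f_t\equiv f\bmod z^m$ and $\p_tf_t|_{t=0}=z^{m'}s$.
\end{lemma}

\begin{proof}
Consider the ideal of those $b\in\CC[X]$ for which there are polynomial $1$-forms $\lambda_a$ such that $b\,\xi=\sum_a\lambda_a(\xi)V_a$ for all tangent vectors $\xi$ at smooth points. By Cramer's rule it contains the $n\times n$ minors of $(V_a)$. So it contains $I_S^k$ for some $k$. Put $m'=(k+1)m$.

Let $e=\ord_0(g\circ f)<m$. The functions $z^{-e}g_i(f)$ have no common zero on $\o\DD$, so $z^e=\sum c_ig_i(f)$ with $c_i\in\mc H$. Taking the $k$-th power, we see that $z^{ke}s$ is an $\mc H$-linear combination of the $V_a(f)$. Hence $z^{m'}s=\sum b_aV_a(f)$ with $b_a\in z^m\mc H$. Set $f_t=\Phi(f,(tb_a))$. For small $t$ the functions $z^{-e}g_i(f_t)$ still have no common zero, so $f_t$ is good.
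\end{proof}

The next proposition gives the frame over which we take the trace. It is essential that the bound on its derivative be linear in $\mc E(f)$, however close the interior of the disc comes to $S$.

\begin{prop}\label{frame}
Along every good disc $f$ there are fields $\sigma_1,\dots,\sigma_n$ which are orthonormal at each point of $\TT$ and satisfy
\begin{align}\label{frameineq}
|\Omega(\sigma_1,\dots,\sigma_n)(\tfrac12)|\geq c,\qquad \sum_i\|\sigma_i'\|_2^2\leq C\mc E(f).
\end{align}
\end{prop}

\begin{proof}
Suppose first that $f$ is holomorphic near $\o\DD$. The spaces $T_{f(z)}X$, $z\neq0$, are spanned by the $V_a(f)$, so they extend across $0$ to a holomorphic subbundle of the trivial bundle. Let $\Theta_0$ be a holomorphic frame of it, written as an $N\times n$ matrix. By the matrix factorization theorem \cite{WM, CG}, a smooth positive definite matrix function on $\TT$ equals $G^*G$, where $G$ is holomorphic in $\DD$, and smooth and invertible on $\o\DD$. Apply this to $\Theta_0^*\Theta_0$. Then $\Theta=\Theta_0G^{-1}$ is a frame with $\Theta^*\Theta=\mathrm{Id}$ on $\TT$. Let $\sigma_i$ be its columns.

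The function $b=1/\Omega(\sigma_1,\dots,\sigma_n)$ is holomorphic and has no zeros for $z\neq0$. The maximal minors of $\Theta$ satisfy $J_I(f)=b\,(\det\Theta_I)^\ell$. Therefore $b$ extends holomorphically to $0$, and by the Cauchy--Binet formula
\begin{align}\label{det}
\log\det\Theta^*\Theta=j(f)-\tfrac2\ell\log|b|.
\end{align}
On $\TT$ this gives $|b|^{2/\ell}=e^{j(f)}\leq C$. The first inequality in (\ref{frameineq}) follows from the maximum principle.

Put $A=\Theta^*z\Theta'$ on $\TT$. Differentiating $\Theta^*\Theta=\mathrm{Id}$ along $\TT$ shows that $A$ is Hermitian. Since $|\Theta v|^2$ is subharmonic for each $v\in\CC^n$, we have $\Theta^*\Theta\leq\mathrm{Id}$ in $\DD$. Thus $2A=\p_r(\Theta^*\Theta)\geq0$ on $\TT$, and in particular $|A|\leq\tr A$.

Let $U$ be the harmonic extension of $j(f)|_\TT$. Then $\frac2\ell\log|b|=U+\frac2\ell(\ord_0b)\log|z|$. By (\ref{det}),
$$0\leq2\tr A=\p_r\log\det\Theta^*\Theta\leq\p_r\big(j(f)\big)-\p_rU\quad\text{on }\TT.$$
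The normal and tangential derivatives of $U$ have the same $L^2$-norm on $\TT$. Hence (\ref{loj}) gives $\|A\|_2^2\leq C\mc E(f)$. This bounds $\Pi(f)z\Theta'=\Theta A$. For the other component, differentiate $\Pi(f)\Theta=\Theta$ along $\TT$ to get
$$(\mathrm{Id}-\Pi(f))\,\p_\theta\Theta=\big(\p_\theta\Pi(f)\big)\Theta,$$
and use (\ref{loj}) again. This proves the second inequality.

For a general good disc, apply the above to $f(tz)$ and let $t\uparrow1$. These discs tend to $f$ in $\mc H^N$, so their energies tend to $\mc E(f)$. A subsequence of the frames converges weakly in $\mc H$ and uniformly on $\o\DD$, and the limit has all the stated properties.
\end{proof}

We now damp the frame where $f(\TT)$ is close to $S$ or to $\p B$. For $0<\kappa\leq1$, put
$$\chi_\kappa=\frac{(1-|w|^2)^3}{1+\kappa\rho^{-2p-2}}.$$

\begin{prop}\label{variation}
There are constants $c_1,C_1>0$ with the following property. For every good disc $f$ and every $\kappa\in(0,1]$, there are holomorphic families $f_{i,t}\equiv f\bmod z^m$ of good discs, $1\leq i\leq n$, with $f_{i,0}=f$ and velocities $s_i$ at $t=0$, such that
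\begin{gather}
\langle s_i,s_k\rangle=\chi_\kappa(f)\,\delta_{ik}\quad\text{on }\TT,\label{v1}\\
|\Omega(s_1,\dots,s_n)(\tfrac12)|^{2/\ell}\geq c_1\exp\Big(3n\int_\TT\log\chi_\kappa(f)\Big),\label{v2}\\
\sum_i\p_t\p_{\bar t}\log\mc E(f_{i,t})\big|_{t=0}\leq C_1/\kappa.\label{v3}
\end{gather}
\end{prop}

\begin{proof}
Let $O$ be an outer function with $|O|^2=\chi_\kappa(f)$ on $\TT$. We have $|d\log\chi_\kappa|\leq C/\rho$ uniformly in $\kappa$. So $O\in\mc H$ and $\|O'/O\|_2^2\leq C\mc E(f)$. Lemma \ref{integrate} gives families with velocities $s_i=z^{m'}O\sigma_i$, and (\ref{v1}) is clear. Since $\log\chi_\kappa\leq0$ and the Poisson kernel at $\frac12$ is at most $3$, (\ref{v2}) follows from (\ref{frameineq}).

As the families are holomorphic, $\p_t\p_{\bar t}\mc E(f_{i,t})|_{t=0}$ is the integral of the Levi form of $(w,v)\mapsto(1+|v|^2)\rho(w)^{-2p}$ at $(f,f')$, evaluated on $(s_i,s_i')$. Using $\chi_\kappa\leq\rho^{2p+2}/\kappa$, we bound it by
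\begin{align*}
&C\int_\TT\rho(f)^{-2p-2}\big(|s_i'|^2+(1+|f'|^2)|s_i|^2\big)\\
&\qquad\leq\frac C\kappa\int_\TT\big(1+|O'/O|^2+|\sigma_i'|^2+|f'|^2\big)\leq\frac C\kappa\,\mc E(f).
\end{align*}
Finally $\p_t\p_{\bar t}\log\mc E\leq\mc E^{-1}\p_t\p_{\bar t}\mc E$, which gives (\ref{v3}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\psi$ and $H$ be given by Lemma \ref{psi}.

\emph{Step 1: the functional.} For small $\epsilon$, the disc $\gamma(\epsilon z)$ is good and has values in $\frac12B$. For a small general $t$, the same holds for $f^0=\Phi(\gamma(\epsilon z),z^mt)$, and moreover $H(f^0(\frac12))\neq0$. We choose three positive numbers $\alpha,\kappa,\eta$, in this order. They depend on $\gamma$.

First take $\alpha$ so small that $\varphi=\varphi_0+\alpha\varphi_1$ satisfies $\int_\TT\varphi(f^0)\leq2$. By Lemma \ref{barrier}, $\rho^{-2p-2}$ is at most a power of $\varphi$ times a constant depending on $\alpha$. So we can next take $\kappa\leq1$ with $1+\kappa\rho^{-2p-2}\leq e^\varphi$. Then
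\begin{align}\label{chi}
-\log\chi_\kappa\leq3\log\varphi_0+\varphi\leq4\varphi.
\end{align}
Last, take $\eta$ with $\eta C_1/\kappa\leq1$ and $\eta\log\mc E(f^0)\leq1$.

Let $\mc A$ be the set of $f\in\mc H^N$ with $f(\o\DD)\subset X\cap B$, $f(\TT)\cap S=\emptyset$ and $f\equiv f^0\bmod z^m$. We give it the topology of uniform convergence. Let $\mc M\subset\mc A$ be the set of good discs with $H(f(\frac12))\neq0$. On $\mc A$ define
$$\mc F(f)=\int_\TT\varphi(f)+\eta\log\mc E(f)-\psi(f(\tfrac12)).$$
Then $\iota=\inf_{\mc M}\mc F$ satisfies $-1\leq\iota\leq\mc F(f^0)\leq3$.

A bound on $\mc F$ bounds $\mc E$. This bounds $f$ in $\mc H^N$ and $\log\rho(f)$ in $W^{1,2}(\TT)$, so it keeps $f(\TT)$ in a compact subset of $B\setminus S$. Also $\mc E$ is lower semicontinuous under weak convergence in $\mc H^N$. Hence the sublevel sets of $\mc F$ in $\mc A$ are compact. Choose $f_k\in\mc M$ with $\mc F(f_k)\to\iota$ and $f_k\to f_*\in\mc A$.

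\emph{Step 2: an extremal disc in $\mc M$.} The limit $f_*$ may meet $S$ at new interior points. We remove them by adding the logarithm of a resultant.

Let $e=\ord_0(g\circ\gamma)<m$, and put $G_i(f)=z^{-e}g_i(f)$ for $f\in\mc A$. The values $G_i(f)(0)$ do not depend on $f$, and we may assume $G_1(f)(0)\neq0$. Choose $r_0<1$ such that the $G_i(f_*)$ have no common zero in $r_0\leq|z|\leq1$, and $G_1(f_*)$ has no zero on $|z|=r_0$. Both properties persist on a small closed ball $\mc V\subset\mc A$ about $f_*$. For $f\in\mc V$, let $z_1,\dots,z_d$ be the zeros of $G_1(f)$ in $|z|<r_0$, counted with multiplicity. Their number is constant if $\mc V$ is small. Let $R(f)$ be the vector of coefficients of the polynomial
$$(\lambda_i)\longmapsto H(f(\tfrac12))\prod_{a=1}^d\Big(\sum_i\lambda_iG_i(f)(z_a)\Big).$$
Then $R(f)\neq0$ if and only if $f\in\mc M$. By the residue theorem and Newton's identities, $R$ is continuous on $\mc V$ and holomorphic along holomorphic families. It is bounded, and we scale it so that $|R|\leq1$.

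For $\delta>0$, the function
$$\mc F_\delta(f)=\mc F(f)+\|f-f_*\|_2^2-\delta\log|R(f)|^2$$
has compact sublevel sets in $\mc V$ and is finite exactly on $\mc V\cap\mc M$. So it attains its minimum at some $f^\delta\in\mc V\cap\mc M$. Comparison with the $f_k$ gives $\limsup_{\delta\to0}\mc F_\delta(f^\delta)\leq\iota$. Since $\mc F(f^\delta)\geq\iota$, it follows that $\mc F(f^\delta)\to\iota$ and $\|f^\delta-f_*\|_2\to0$. By compactness, $f^\delta\to f_*$ uniformly. Fix $\delta$ so small that $f=f^\delta$ is an interior point of $\mc V$ and $\mc F(f)\leq4$. Then
\begin{align}\label{five}
\int_\TT\varphi(f)\leq5.
\end{align}

\emph{Step 3: the maximum principle.} The families $f_{i,t}$ of Proposition \ref{variation} lie in $\mc V\cap\mc M$ for small $t$. So
$$\sum_i\p_t\p_{\bar t}\mc F_\delta(f_{i,t})\big|_{t=0}\geq0.$$
We estimate each contribution to this sum. Since $\p\bar\p\varphi_0(\xi,\bar\xi)\leq2(1-|w|^2)^{-3}|\xi|^2$, the function $\varphi_0$ contributes at most $2n$ by (\ref{v1}). The function $\alpha\varphi_1$ contributes at most $0$, by (\ref{v1}) and Lemma \ref{barrier}. The term $\eta\log\mc E$ contributes at most $1$ by (\ref{v3}), and $\|f-f_*\|_2^2$ at most $n$. The term $-\delta\log|R|^2$ is superharmonic in $t$. Therefore
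$$\sum_i\p\bar\p\psi\big(s_i(\tfrac12),\o{s_i(\tfrac12)}\big)\leq3n+1.$$
Combining this with (\ref{psiineq}), (\ref{v2}), (\ref{chi}) and (\ref{five}), we get
$$(3n+1)^n\geq c\,c_1e^{-60n}\,|h(f(\tfrac12))|^{-\beta}.$$
No constant in this inequality depends on $\gamma$, so $f$ is the required disc.
\end{proof}

\section{Lower semicontinuity of minimal log discrepancies}

In this section we prove Theorem \ref{thmB} and Corollary \ref{corC}. Up to and including Proposition \ref{kltcase}, we assume that $X$ is $\QQ$-factorial and klt, and that $(X,\Delta)$ is lc. Let $E$, $W$ and $x$ be as in Theorem \ref{thmB}. After shrinking $X$, we may assume that it is closed in $\CC^N$ with $N>n$, that $x=0$, and that $\ell K_X\sim0$.

\subsection{A finite-dimensional model of the space of discs}

Choose linear coordinates $w=(u,v)\in\CC^n\times\CC^{N-n}$ and polynomials $F=(F_1,\dots,F_{N-n})$ vanishing on $X$, with $\det\p_vF\not\equiv0$ on $X$. Then $X$ is an irreducible component of $\{F=0\}$. Choose a polynomial multiple $h$ of $\det\p_vF$, not identically zero on $X$, which vanishes on the other components, on $\mathrm{Supp}\,\Delta$ and on $W$. There is a polynomial matrix $M$ with
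\begin{align}\label{adj}
M\,\p_vF=h\,\mathrm{Id}.
\end{align}
Where $h\neq0$, the set $\{F=0\}$ coincides with $X$, and $u:X\to\CC^n$ is \'etale.

Fix an $h$-resolution $\pi:Y\to X$, with ideal $\mathfrak a$ and divisor $D=\sum D_k$, such that $E$ is one of the $D_k$ and $\pi^{-1}(x)$ is a union of some of them. Let $S\subset\{h=0\}$ be the set over which $\pi$ is not an isomorphism. It has codimension at least two and contains $\Sing X$ and $x$.

Write $du=du_1\wedge\dots\wedge du_n$, $a_k=a_{D_k}(X,\Delta)\geq0$ and $a_E=a_E(X,\Delta)$. The divisor $\Gamma=\dv_X(du)+\Delta$ represents $K_X+\Delta$ and is supported in $\{h=0\}$. By the definition of log discrepancies,
\begin{align}\label{jac}
\dv_Y(\pi^*du)+D=\pi^*\Gamma+\sum a_kD_k=:\sum l_kD_k.
\end{align}

A holomorphic map $f$ from a disc to $X$ with $h\circ f\not\equiv0$ has a unique lift $\tilde f$ to $Y$. Let $E^\circ$ be the set of points of $E$ lying on no other $D_k$.

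\begin{defn}
A germ $\gamma:(\CC,0)\to X$ with $h\circ\gamma\not\equiv0$ is \emph{transversal} if $\tilde\gamma(0)\in E^\circ$ and $\tilde\gamma'(0)\notin TE$. A map $f$ to $X$, holomorphic near a closed disc $\o\DD_\varrho=\{|z|\leq\varrho\}$, is \emph{admissible} if its germ at $0$ is transversal and $f(\o\DD_\varrho\setminus\{0\})\cap S=\emptyset$.
\end{defn}

Fix $m\geq\max(\ord_Eh+1,\ \ord_E\mathfrak a+2)$. The lift of a transversal germ is obtained by dividing the pull-backs of generators of $\mathfrak a$ by $z^{\ord_E\mathfrak a}$. So the $1$-jet of the lift is determined by the germ modulo $z^m$, and any germ in $X$ congruent to a transversal one modulo $z^m$ is transversal. The classes of transversal germs form a subset $\mc C\subset(\CC[z]/z^m)^N$. It is the image of a locally closed set of jets of $Y$, and so it is constructible.

\begin{lemma}\label{limit}
There is a germ $f_0$ with $f_0(0)=x$ and $h\circ f_0\not\equiv0$ which is a uniform limit of admissible maps on some $\o\DD_\varrho$.
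\end{lemma}

\begin{proof}
Since $\pi(E)=W$ and $E^\circ$ is dense in $E$, there are transversal germs $\gamma_i$ with $\gamma_i(0)\to x$. They satisfy $\ord_0\gamma_i^*I_S\leq\ord_Eh<m$. Theorem \ref{thmA} gives discs $f_i:\DD\to X\cap B$, admissible on every smaller disc, with $f_i(0)=\gamma_i(0)$ and $|h(f_i(\frac12))|\geq c$. Now apply Montel's theorem.
\end{proof}

Among all such germs, fix $f_0$ for which $d=\ord_0(h\circ f_0)\geq1$ is minimal. Fix also an integer $r$ with $r\geq m$ and $r\geq l_k$ for all $k$.

The following construction is that of \cite{Dr}, carried out with convergent series. Consider the affine space of pairs $\xi=(q,P)$, where $q\in\CC[z]$ is monic of degree $d$ and
$$P=(P_u,P_v)\in\CC[z]^n\times\CC[z]^{N-n},\qquad\deg P_u<(r+1)d,\quad\deg P_v<rd.$$
Let $Z$ be the algebraic subset defined by
\begin{align}\label{Z}
q\mid h(P),\qquad q^{r+1}\mid M(P)F(P).
\end{align}

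Let $f$ be a map to $X$, holomorphic near some $\o\DD_\varrho$, such that $h\circ f$ has $d$ zeros in this disc and none on its boundary. Define $\tau(f)=(q,P)$ as follows: $q$ is the monic polynomial with these zeros, $P_u$ is the remainder of $u\circ f$ modulo $q^{r+1}$, and $P_v$ is the remainder of $v\circ f$ modulo $q^r$. Then $P=f+(q^{r+1}b_1,q^rb_2)$ with $b_1,b_2$ holomorphic. So $q\mid h(P)$, and (\ref{adj}) gives
$$M(P)F(P)\equiv q^rh(f)\,b_2\equiv0\bmod q^{r+1}.$$
Thus $\tau(f)\in Z$. By Cauchy's formula, $\tau$ is continuous for uniform convergence and holomorphic along holomorphic families. Put $\xi_0=\tau(f_0)=(z^d,P_0)$, computed on a disc where $h\circ f_0$ vanishes only at $0$.

\begin{lemma}\label{model}
There are $\varrho>0$, a Euclidean neighbourhood $Z'$ of $\xi_0$ in $Z$, and maps $f_\xi:\o\DD_\varrho\to X$ for $\xi=(q,P)\in Z'$, holomorphic in $(z,\xi)$, with the following properties.
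\begin{enumerate}
\item The roots of $q$ lie in $\DD_\varrho$, and $h(f_\xi)/q$ is holomorphic without zeros.
\item We have $u\circ f_\xi=P_u$ and $f_\xi\equiv P\bmod q^r$. In particular, $\tau(f_\xi)=\xi$.
\item The degree $\lambda$ of the divisor $f_\xi^*\Gamma$ on $\o\DD_\varrho$ does not depend on $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taylor's formula gives
$$F(u,v+h(w)y)=F(w)+h(w)\,\p_vF(w)\,y+h(w)^2Q(w,y),$$
where $Q$ is polynomial and of order at least two in $y$. By the implicit function theorem, the equation $b+y+M(w)Q(w,y)=0$ has a holomorphic solution $y=y(w,b)$ near $(w,b)=(0,0)$, with $y(w,0)=0$.

The quotient $h(P)/q$ does not vanish at $(z,\xi)=(0,\xi_0)$, because $P_0\equiv f_0\bmod z^{2d}$. By (\ref{Z}), the function $b=M(P)F(P)/h(P)^2$ is therefore holomorphic near this point and divisible by $q^{r-1}$. In particular it vanishes at this point, and we may set
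$$f_\xi=\big(P_u,\ P_v+h(P)\,y(P,b)\big).$$
Then $f_\xi\equiv P\bmod q^r$, which gives (1) and (2) for small $\varrho$ and $Z'$. By (\ref{adj}) we have $M(P)F(f_\xi)=0$, and $M(P)$ is invertible away from the roots of $q$. So $F(f_\xi)=0$, and (1) shows that $f_\xi$ has values in $X$. Near $x$, the divisor $\Gamma$ is a real combination of divisors of regular functions that vanish only inside $\{h=0\}$. Hence (3) follows from the argument principle, after shrinking $\varrho$ and $Z'$.
\end{proof}

Let $\Sigma\subset Z$ be the set of $(q,P)$ such that $q(0)=0$, the class of $P$ modulo $z^m$ lies in $\mc C$, and $P(z)\notin S$ at each nonzero root of $q$. This set is constructible, so its Euclidean closure $\o\Sigma$ is algebraic. If $\tau(f)=(q,P)$, then $f\equiv P\bmod q^r$, and $f$ can meet $S$ only at roots of $q$. Consequently
\begin{align}\label{iff}
f\text{ is admissible}\iff\tau(f)\in\Sigma.
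\end{align}
In particular, $\xi_0\in\o\Sigma$.

\subsection{Application to minimal log discrepancies}

The formula $(q,P)\mapsto P(0)$ defines a morphism $\o\Sigma\to W$. Let $\Sigma_x$ be its fibre over $x$, which contains $\xi_0$. We bound the dimension of $\o\Sigma$ from below and that of $\Sigma_x$ from above.

\begin{lemma}\label{lower}
$\dim_{\xi_0}\o\Sigma\geq n(r+1)d-\lambda-a_E$.
\end{lemma}

\begin{proof}
Local dimension is upper semicontinuous, so it suffices to prove the bound at each $\xi=(q,P)\in\Sigma\cap Z'$. The map $f=f_\xi$ is admissible by (\ref{iff}). Let $\mc O$ be the ring of functions holomorphic near $\o\DD_\varrho$. Let $\mc N$ be the $\mc O$-module of sections $s$ of $\tilde f^*TY$ with $s(0)\in TE$. The differential of $u\circ\pi$ embeds $\mc N$ in $\mc O^n$ with colength
$$1+\deg\tilde f^*\dv_Y(\pi^*du)=1+\lambda+\sum_k(a_k-1)\deg\tilde f^*D_k,$$
where we used (\ref{jac}). The point $z=0$ contributes $a_E-1$ to the last sum. At the other points $\tilde f$ meets only non-exceptional components, and for these $a_k\leq1$ because $\Delta$ is effective. So the colength is at most $\lambda+a_E$. We can therefore choose
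$$s_1,\dots,s_\nu\in\mc N,\qquad\nu\geq n(r+1)d-\lambda-a_E,$$
whose images in $(\mc O/q^{r+1})^n$ are linearly independent over $\CC$.

Choose also a section $s_0$ of $\tilde f^*TY$ with $s_0(0)\notin TE$. A neighbourhood of the graph of $\tilde f$ is fibrewise biholomorphic to a neighbourhood of the zero section of $\tilde f^*TY$ (see \cite{Fo}). Hence there is a holomorphic deformation of $\tilde f$ with parameters $(t_0,\dots,t_\nu)$ and velocities $s_0,\dots,s_\nu$. The condition that $0$ be mapped to $E$ determines $t_0$ as a function of $t=(t_1,\dots,t_\nu)$, with $t_0=O(|t|^2)$. We obtain a family $\tilde f_t$ with $\tilde f_t(0)\in E$ and velocities $s_1,\dots,s_\nu$.

For small $t$ the map $\pi\circ\tilde f_t$ is admissible. Indeed, on a fixed small disc $\tilde f_t$ meets $D$ only at $0$, and transversally. On the rest of $\o\DD_\varrho$ it avoids $\pi^{-1}(S)$ by compactness. So $t\mapsto\tau(\pi\circ\tilde f_t)=(q_t,P_t)$ is a holomorphic map into $\Sigma$. Suppose its derivative at $0$ vanishes in some direction. Differentiating
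$$u\circ\pi\circ\tilde f_t=P_{t,u}+q_t^{r+1}b_t$$
shows that the corresponding combination of the $s_i$ has image $0$ modulo $q^{r+1}$. The direction is then zero. So the map is an immersion at $0$, and $\dim_\xi\o\Sigma\geq\nu$.
\end{proof}

\begin{lemma}\label{upper}
$\dim_{\xi_0}\Sigma_x\leq n(r+1)d-\lambda-\mld(x;X,\Delta)$.
\end{lemma}

\begin{proof}
Let $\xi=(q,P)\in\Sigma_x\cap Z'$. Then $f_\xi(0)=x$, and $f_\xi$ is a uniform limit of admissible maps. By the minimality of $d$, we must have $q=z^d$. So $h\circ f_\xi$ vanishes only at $0$, and $\ord_0f_\xi^*\Gamma=\lambda$.

Choose a connected complex manifold $T\subset\Sigma_x\cap Z'$ of dimension $\dim_{\xi_0}\Sigma_x$. After shrinking $T$, the order $\ord_0f_\xi^*\mathfrak a$ is constant on it. The lifts $\tilde f_\xi(z)$ are then holomorphic in $(z,\xi)$.

Fix $\xi_1\in T$. Let $y_k$ be local equations of the components $D_k$ through $\tilde f_{\xi_1}(0)$. Near $(0,\xi_1)$, the function $y_k(\tilde f_\xi(z))$ vanishes only on $\{z=0\}$. So it is $z^{m_k}$ times a unit, with $m_k\geq1$. It follows that the derivative of $\tilde f_\xi$ along any tangent vector of $T$ at $\xi_1$ is a germ of a section of $\tilde f_{\xi_1}^*TY(-\log D)$.

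By (\ref{jac}), the differential of $u\circ\pi$ maps the module of such germs onto a submodule $\mc N\subset\CC\{z\}^n$ of colength
$$L=\sum m_kl_k=\lambda+\sum m_ka_k.$$
One of these $D_k$ has centre $x$, and all $a_k\geq0$. Hence $L\geq\lambda+\mld(x;X,\Delta)$. Also $\sum m_k\leq\ord_0(h\circ f_{\xi_1})=d$, so $L\leq rd$ and $\mc N\supset z^{(r+1)d}\CC\{z\}^n$. The elements of $\mc N$ that are polynomial of degree less than $(r+1)d$ therefore form a space of dimension $n(r+1)d-L$.

A tangent vector $(\dot P_u,\dot P_v)$ of $T$ at $\xi_1$ has $\dot P_u$ in this space, since $u\circ f_\xi=P_u$. If $\dot P_u=0$, then the derivative of $f_\xi$ vanishes, because $u$ is \'etale where $h\neq0$. Then $\dot P_v=0$ too, since $P_v$ is the remainder of $v\circ f_\xi$ modulo $z^{rd}$. Thus $\dim T\leq n(r+1)d-L$.
\end{proof}

\begin{prop}\label{kltcase}
Inequality (\ref{main}) holds if $X$ is $\QQ$-factorial and klt and $(X,\Delta)$ is lc.
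\end{prop}

\begin{proof}
The theorem on the dimension of fibres gives $\dim_{\xi_0}\Sigma_x\geq\dim_{\xi_0}\o\Sigma-\dim W$. Now combine Lemmas \ref{lower} and \ref{upper}.
\end{proof}

We return to an arbitrary log pair.

\begin{proof}[Proof of Theorem \ref{thmB}]
If $(X,\Delta)$ is not lc at $x$, the left side of (\ref{main}) is $-\infty$. So we may assume that $X$ is affine and $(X,\Delta)$ is lc. Take $\nu:(X',\Delta')\to(X,\Delta)$ as in Lemma \ref{dlt}. The two pairs have the same log discrepancies.

The centre $W'$ of $E$ on $X'$ maps onto $W$. Let $W''$ be an irreducible component of $W'\cap\nu^{-1}(x)$, so that $\dim W''\geq\dim W'-\dim W$. Every divisor with centre $W''$ on $X'$ has centre $x$ on $X$. For a general closed point $x'\in W''$, Lemma \ref{generic} and Proposition \ref{kltcase} give
\begin{align*}
\mld(x;X,\Delta)&\leq\mld(\eta_{W''};X',\Delta')=\mld(x';X',\Delta')-\dim W''\\
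&\leq a_E(X,\Delta)+\dim W'-\dim W''\leq a_E(X,\Delta)+\dim W.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Apply Theorem \ref{thmB} to a prime divisor $E\subset X$ through $x$. Since $a_E(X,\Delta)\leq1$, we get $\mld(x;X,\Delta)\leq n$.

For the semicontinuity we may remove the closed non-lc locus. Fix $t\in\RR$, and let $X_t$ be the set of closed points with $\mld(x;X,\Delta)\leq t$. If $t\geq n$, it contains all closed points. If $t<n$, it lies in $\Sing X\cup\mathrm{Supp}\,\Delta$. In that case let $W$ be an irreducible component of its Zariski closure. As $X_t\cap W$ is dense in $W$, Lemma \ref{generic} gives $\mld(\eta_W;X,\Delta)+\dim W\leq t$. By Theorem \ref{thmB}, every closed point of $W$ then belongs to $X_t$. Hence $X_t$ is closed.
\end{proof}

\end{document}
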